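# Branching vector addition systems with nested zero tests, and the decision problem for adjoint logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reachability is decidable for branching vector addition systems with nested zero tests: non-reachability is always witnessed by a semilinear inductive invariant. We use this to determine, for every finite theory of modes, whether type inhabitation in adjoint natural deduction is decidable, both with and without additives. The theorem also shows that two-variable first-order logic $\mathrm{FO}^2(<,+1,\sim)$ on data trees is decidable, a question open since 2006.

## 1. Introduction

Adjoint logic [2, 3] combines linear, affine, strict and unrestricted reasoning along a preorder of *modes*. Jang, Roshal, Pfenning and Pientka [1] turn it into a typed functional language and give a type-checking algorithm. We ask for which mode theories one can decide whether a type is inhabited, that is, whether a proposition is provable.

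Without additives, a cut-free proof is a tree along which multisets of hypotheses are added. It therefore resembles a run of a branching vector addition system with states (BVASS). However, passing to a mode $m$ requires the absence of every hypothesis whose mode is not $\ge m$. This tests *some* counters for zero, so one must handle branching and zero tests together.

### Previous results

- Without branching, reachability is decidable (Mayr [4]), even with nested zero tests (Reinhardt [5]; see also [6]).
- With branching and without zero tests, reachability was proved decidable in July 2026 by Bizière, Leroux and Sutre [7]. By [8], this decides multiplicative exponential linear logic.
- Linear logic with additives is undecidable [9], while its affine and contractive variants are decidable [10, 11, 12]. Multiplicative logic with one unrestricted and two incomparable linear subexponentials is undecidable (Chaudhuri [13]).
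- Satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on data trees was left open in [14]. Jacquemard, Segoufin and Dimino [15] proved it equivalent to reachability in *extended* BVASS, a model not covered by the theorem of [7].

### New results

Hierarchical systems, defined in Section 2, include BVASS with any number of nested zero tests.

**Theorem A.** *Let $\mathcal S$ be a hierarchical system, and let $L,U$ be semilinear sets of configurations with $\mathrm{Reach}(\mathcal S,L)\subseteq U$. Then some semilinear set $I$ with $L\subseteq I\subseteq U$ is closed under the rules of $\mathcal S$. In particular, reachability is decidable for BVASS with nested zero tests.*

A mode is *linear* if it admits neither weakening nor contraction. A *linear diamond* consists of modes $r\le a,b\le t$ with $a,b$ linear and incomparable. A *component* of a mode theory is a connected component of its comparability graph.

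**Theorem B.** *Fix a finite mode theory.*

1. *Provability in adjoint logic without additives is undecidable if and only if some component contains both a mode with contraction and a linear diamond.*
2. *Provability in full adjoint logic is undecidable if and only if some component contains both a mode with contraction and a linear mode.*

*The same holds for type inhabitation in the calculus of [1].*

**Theorem C.** *Reachability in extended BVASS is decidable. Hence so are satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite data trees and observational equivalence for the fragment of ML studied in [16].*

To my knowledge, Theorem A is new already for a single zero-tested counter. The main new content of Theorem B is the decidable side of part 1. Its undecidable sides adapt the encodings of [9, 13]. The algorithms are enumerative, and we obtain no complexity upper bound.

### Method

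The proof of Theorem A is self-contained and does not use [7]. It has two main steps.

1. The directions in which a run can be pumped span a cone with polyhedral closure (Sections 3–5). We describe these directions by a finite grammar over rational vectors and solve that grammar.
2. Reachability is *continuous*: the leaves can be enlarged to a semilinear set without leaving a given semilinear bound (Sections 6–7).

An induction on dimension then gives the invariant.

Several ingredients are borrowed. Ordering and amalgamating runs goes back to Jančar [17] and Leroux [18], and for trees to [19]. Linearization and induction on dimension are due to Leroux [18]. Forward-only constructions of invariants appear in [7, 20]. Our order on runs uses Friedman's gap condition [21].

We freely use Dickson's and Gordan's lemmas, Carathéodory's theorem and Fourier–Motzkin elimination. We also use that the semilinear subsets of $\mathbb Z^d$ are exactly those definable in Presburger arithmetic [22], which is decidable. Affine subspaces are rational, and trees have their root at the top.

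## 2. Hierarchical systems

A *system* $\mathcal S$ has counters $1,\dots,d$ and finitely many states. Each state $q$ has a set $\Lambda(q)$ of *live* counters. Let $N_q$ be the set of vectors in $\mathbb N^d$ supported in $\Lambda(q)$. A *configuration* is a pair $(q,x)$ with $x\in N_q$.

There are finitely many *rules* $(q;q_1,\dots,q_k;a)$, with $k\ge0$, $a\in\mathbb Z^d$ and *head* $q$. From configurations $(q_1,x_1),\dots,(q_k,x_k)$, this rule produces
$$(q,\ a+x_1+\dots+x_k),$$
provided that the result is a configuration. Entering $q$ thus tests every counter outside $\Lambda(q)$ for zero.

A *derivation* is a finite ordered tree of configurations. Each node is either a leaf designated as an *assumption*, or is produced from its children by a specified rule. We write $(q_n,x_n)$ for the label of node $n$. A *run* is a derivation without assumptions. A *context* has exactly one assumption, its *hole*, and its *spine* is the path from the hole to the root.

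The set $\mathrm{Reach}(\mathcal S,L)$ consists of the roots of derivations with assumptions in $L$. The reachability problem asks for membership in $\mathrm{Reach}(\mathcal S,\emptyset)$. By numbering the states, we regard sets of configurations as subsets of $\mathbb Z^{1+d}$.

The *state graph* has edges $q_i\to q$ for each rule. The system is **hierarchical** if every closed walk contains a state whose live set is included in the live sets of all states of that walk.

In a BVASS, all counters are always live. In a *BVASS with nested zero tests*, the live sets form a chain. Both are hierarchical.

Order the states of a hierarchical system as follows. Choose a strongly connected component and a state with least live set in it. Declare that state least, delete it, and repeat. The resulting linear order satisfies:

> **(H)** If $q$ is the least state of a closed walk, then $N_q\subseteq N_{q'}$ for every state $q'$ of the walk.

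Through Section 7, all systems are hierarchical and carry such an order.

## 3. Pumping runs

A *loop at $q$* is a context whose hole and root have state $q$ and whose spine has only states $\ge q$. A hole on its own is a trivial loop. By (H), adding a vector of $N_q$ to every spine node gives another loop.

For a node $n$ labelled $(q,x)$, put
$$T_n=\{(u,v)\in N_q^2:\text{some loop at $q$ has hole vector }x+u\text{ and root vector }x+v\}.$$
Shifting and composing loops shows that $T_n$ is reflexive, transitive and closed under addition, and that it grows with $x$. Put $W_n=\mathbb Q_{\ge0}N_q$ and $\widehat T_n=\mathbb Q_{\ge0}T_n$. Then $\widehat T_n$ is a convex cone and a reflexive, transitive relation on $W_n$.

**Lemma 1 (cancellation).** *Let $u,v,z\in W_n$. Suppose that $(u+z,v+z)$ and $p=(p^-,p^+)$ belong to $\widehat T_n$, and that $\operatorname{supp}z\subseteq\operatorname{supp}(p^-+p^+)$. Then $(u,v)+p\in\widehat T_n$.*

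*Proof.* Let $h=(p^-+p^+)/2$ and choose $k\ge1$ with $z/k\le h$. For $0\le i\le k$, put $y_i=h+((k-i)u+iv)/k$.

Each pair $(y_i,y_{i+1})$ is $(u+z,v+z)/k$ plus a nonnegative diagonal pair. Each of $(u+p^-,y_0)$ and $(y_k,v+p^+)$ is $p/2$ plus a nonnegative diagonal pair. Conclude by transitivity. ∎

A *pump* of a run or context is a family $w=(w_n)_n$ with $w_n=(u_n,v_n)\in T_n$ and
$$u_n=\sum_{m\text{ child of }n}v_m\qquad\text{for every node $n$ other than the hole.}\tag{1}$$
Pumps are closed under addition. A *rational pump* is defined in the same way using $\widehat T_n$. Some positive integer multiple of a rational pump is a pump.

Given a pump, replace each node $n$ by a loop from $x_n+u_n$ to $x_n+v_n$. Call the hole of this loop $n^-$ and its root $n^+$. The node $n^-$ takes over the rule of $n$, and its children are the nodes $m^+$ for the children $m$ of $n$. By (1), the result is again a run or context, called an *extension*. An extension of a loop is a loop.

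**Lemma 2 (transport).** *Let $\sigma'$ be an extension of a run $\sigma$, with pump $w$.*

(a) *If $(\bar u,\bar v)$ is a pump of $\sigma'$, then $\big(w_n+(\bar u_{n^-},\bar v_{n^+})\big)_n$ is a pump of $\sigma$.*

(b) *For every pump $w'$ of $\sigma$, there is a pump $(\bar u,\bar v)$ of $\sigma'$ with $(\bar u_{n^-},\bar v_{n^+})=w'_n$ for all $n$.*

*Proof.* (a) Extend the loop inserted at $n$ by the restriction of $(\bar u,\bar v)$. This proves membership in $T_n$. Equation (1) follows from the equations at $n$ and at $n^-$.

(b) Assign $w'_n$ to $n^-$, which is allowed because $x_{n^-}\ge x_n$. Assign $(v'_n,v'_n)$ to the other spine nodes of that loop, which is allowed by (H). Assign zero to its remaining nodes. ∎

A *marked run* $(\tau,a,b)$ is a run with two distinguished nodes.

**Lemma 3 (finite basis).** *Every set of marked runs has a finite subset $\mathcal B$ such that each member $(\tau',a',b')$ of the set is an extension of some $(\tau,a,b)\in\mathcal B$, with $a^-=a'$ and $b^+=b'$.*

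*Proof.* We first prove the version of the gap theorem that we need. Consider a well-quasi-ordered (wqo) alphabet whose letters have an arity and a *priority* from a finite linear order. Comparable letters are required to have equal arity and priority. For trees over this alphabet, define $s\preceq t$ recursively to mean that $t$ has a node $n$ such that:

- the letter at $n$ is at least the root letter of $s$;
- all nodes from the root of $t$ to $n$ have priority at least that of $n$;
- each immediate subtree of $s$ is $\preceq$ the corresponding immediate subtree of $n$.

Such embeddings compose. We show that $\preceq$ is a wqo, by induction on the number of priorities carried by letters of positive arity. If there are none, all trees are single letters.

Otherwise let $p$ be the least such priority. Call a tree a *$p$-tree* if its root has positive arity and priority $p$. Two observations apply.

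(i) A $p$-tree that embeds in a subtree of $t$ embeds in $t$, since all inner nodes have priority at least $p$.

(ii) If $\mathcal U$ is a wqo set of $p$-trees, then the trees whose maximal $p$-subtrees lie in $\mathcal U$ form a wqo. To see this, collapse these subtrees to new nullary letters of priority $p$, ordered by $\preceq$, and apply the induction hypothesis. An embedding of collapsed trees gives an embedding of the original trees.

Suppose there is an infinite bad sequence of $p$-trees. Choose one, $t_1,t_2,\dots$, with each successive tree of minimal size. Let $\mathcal U$ be the set of proper $p$-subtrees of the $t_i$.

The set $\mathcal U$ is wqo, by Nash-Williams' argument. Indeed, a bad sequence in $\mathcal U$ has a tail $s_1,s_2,\dots$ in which $s_1$ comes from some $t_i$ and all terms come from trees $t_j$ with $j\ge i$. By (i), the sequence $t_1,\dots,t_{i-1},s_1,s_2,\dots$ is bad, contradicting minimality.

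By (ii), the immediate subtrees of the $t_i$ form a wqo. Comparing root letters and tuples of immediate subtrees gives $t_i\preceq t_j$ for some $i<j$, a contradiction. So the $p$-trees form a wqo, and by (ii) so do all trees.

Now give each node of a marked run its state as priority. Its letter records its rule, its vector, the vectors of its children, whether it is $a$, and which child, if any, is $b$. Compare vectors componentwise and everything else by equality. When comparing whole runs, also require equal root states, increasing root vectors, and agreement on whether $b$ is the root. This is still a wqo, so every set has a finite basis.

An embedding exhibits an extension. Let $n^-$ be the image of $n$. Let $n^+$ be the corresponding child of the image of the parent of $n$, or the root if $n$ is the root. The priority condition says that the context between $n^-$ and $n^+$ is a loop, and equality of rules gives (1). ∎

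## 4. Cone grammars

Call a subset of $\mathbb Q^e$ *definable* if it is a Boolean combination of homogeneous rational linear inequalities. Definable sets are closed under projection. By Carathéodory's theorem, the convex cone generated by a definable set is definable. The closure of a definable convex cone is a convex finite union of rational polyhedral cones, so it is rational polyhedral.

A *cone grammar* has finitely many variables $X$, each with a domain $W_X=\mathbb Q_{\ge0}^{e_X}$. It has finitely many productions $X\leftarrow X_1,\dots,X_k$, each with a definable relation between the values of its premises and its conclusion. For each $X$ we always include productions deriving $0$, and deriving $x+y$ from $x$ and $y$. The set $\mathrm{val}(X)$ of values with a finite derivation is therefore a convex cone.

A *path* is a sequence of production instances, each with one designated premise, in which each conclusion is the next designated premise. The grammar is *monotone* if its variables can be linearly ordered so that the following holds.

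> If a path leads from a value $x$ of $X$ to a value $y$ of $X$ through variables $\ge X$, and $z\in W_X$, then there is a path from $x+z$ to $y+z$ with the same productions, designated positions and non-designated premises.

**Proposition 4.** *In a monotone cone grammar, every set $\mathrm{val}(X)$ is definable.*

*Proof.* We induct on the number of variables. Let $X$ be the least variable and $K=\mathrm{val}(X)$. It suffices to prove that $K$ is definable. We can then quantify all $X$-premises over $K$, which leaves a monotone grammar with fewer variables.

A *piece* is a derivation whose root is a conclusion of variable $X$ and whose other $X$-nodes are unproved leaves, called *inputs*. Its *effect* is its root value minus the sum of its inputs. For a set $J$ of coordinates, let $E_J$ be the convex cone generated by the effects of the pieces whose inputs and root are supported in $J$.

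*Each $E_J$ is definable.* Delete $X$ and give every other variable extra coordinates in $\mathbb Q_{\ge0}^J$. In each remaining production, let the former $X$-premises range freely over $\mathbb Q_{\ge0}^J$. Let the extra coordinates of the conclusion be the sum of these values and of the extra coordinates of the other premises.

The new grammar is monotone, so its sets of values are definable by induction. Its extra coordinates record the sum of the inputs. Applying one production for $X$ shows that the effects in question form a definable set.

Take a finite list of linear forms containing the coordinate forms and all forms used to define the sets $E_J$. A *cell* is a class of vectors with the same sign pattern on this list. We finish by showing that $K$ is a union of cells.

Let $y\in K$, and let $y'$ lie in the same cell. Let $x_1,\dots,x_N$ be the values at all $X$-nodes of a derivation of $y$. Put $a=\sum_i x_i\in K$ and $J=\operatorname{supp}a$. Cut the derivation at its $X$-nodes. The effects of the resulting pieces sum to $y$, so $y\in E_J$. For small rational $\varepsilon>0$, the vector
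$$f=y'-\varepsilon Ny$$
is in the cell of $y$. Hence $f\ge0$ and $f\in E_J$.

*Step 1: $\varepsilon a+f\in K$.* Write $f$ as the sum of the effects of finitely many pieces, with $r$ inputs in total, all supported in $J$. Choose $k\ge1$ such that every input $x$ satisfies $x/k\le\varepsilon a/(r+1)$.

Suppose that $p\in K$ and $p\ge\varepsilon a$. Scale the pieces by $1/k$. By monotonicity, we can raise their inputs one at a time to $p/(r+1)\in K$ without changing their effects. Adding their roots and one more copy of $p/(r+1)$ gives $p+f/k\in K$. Start from $p=\varepsilon a$ and repeat this $k$ times.

*Step 2: $y'\in K$.* Scale the derivation of $y$ by $\varepsilon$, and apply monotonicity to the path from its $i$-th $X$-node to the root. This gives, for all $z\ge0$,
$$z+\varepsilon x_i\in K\ \Longrightarrow\ z+\varepsilon y\in K.$$
Starting from $f+\varepsilon\sum_i x_i$, replace each $x_i$ in turn by $y$. We obtain $f+\varepsilon Ny=y'\in K$. ∎

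## 5. Pumping cones are polyhedral

Fix a state $q$ and an affine subspace $A\subseteq\mathbb Q^d$ with direction space $V$. Let $\mathcal D$ be the set of runs with root in $\{q\}\times A$. For $\sigma\in\mathcal D$, let $M(\sigma)$ be the monoid of pumps with $v_{\rm root}\in V$. These are exactly the pumps whose extensions stay in $\mathcal D$. Put
$$P_\sigma=\{v_{\rm root}:w\in M(\sigma)\}.$$

**Proposition 5.** *For every $\rho\in\mathcal D$, the closure of $\mathbb Q_{\ge0}P_\rho$ is a rational polyhedral cone.*

*Proof.* We construct a monotone cone grammar that derives only rational pumps, and derives every pump in $M(\rho)$ up to an arbitrarily small error. The construction need not be effective.

**Finite data.** Consider the marked runs $(\tau,a,b)$ such that $\tau\in\mathcal D$, the node $a$ is strictly below $b$, and the context $\tau[a,b]$ with hole $a$ and root $b$ is a loop. Let $\mathcal B$ be a finite basis of this set, given by Lemma 3. Let $\mathcal H$ consist of $\rho$ and the runs occurring in $\mathcal B$.

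For each $\sigma\in\mathcal H$, choose finitely many elements of $M(\sigma)$ with the same linear span as $M(\sigma)$, and let $g^\sigma$ be their sum.

Let $\sigma\in\mathcal H$ and let $n$ be a node of $\sigma$. Say that $(\tau,a,b)\in\mathcal B$ *fits* $(\sigma,n)$ if $\sigma$ and $\tau$ have a common extension in $\mathcal D$ with $n^-=a^-$ and $n^+=b^+$. In that case $q_n=q_a=q_b$. Put
$$\delta=(x_a-x_n,\ x_b-x_n).$$
For a pump $w'$ of $\tau$, write $\partial w'=(u'_a,v'_b)$. If $w\in M(\sigma)$ and $w'\in M(\tau)$ are the pumps giving a common extension as above, then
$$w_n=\delta+\partial w'.\tag{2}$$

Let $U_n$ be the linear span of the $n$-components of the elements of $M(\sigma)$. Given $w''\in M(\tau)$, lift it to the common extension by Lemma 2(b), and then apply Lemma 2(a). This gives an element of $M(\sigma)$ with $n$-component $w_n+\partial w''$. Hence $\partial w''\in U_n$. By (2), also $\delta\in U_n$.

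In particular $\partial g^\tau\in U_n$. So for a sufficiently large integer $N$, the pair
$$p=Ng^\sigma_n-\partial g^\tau\tag{3}$$
is a combination, with strictly positive coefficients, of the $n$-components of the chosen spanning pumps. Thus $p\in\widehat T_n$ and $\operatorname{supp}\delta\subseteq\operatorname{supp}p$. Fix such $N$ and $p$ for each of the finitely many fits.

**The grammar.** For each node $n$ of each $\sigma\in\mathcal H$, introduce a variable $\mathsf T_{\sigma,n}$ with domain $W_n^2$ and a variable $\mathsf K_{\sigma,n}$ with domain $W_n$. Besides zero and sums, there are three kinds of production.

**(P1)** $\mathsf T_{\sigma,n}$ derives $(z,z)+sg^\sigma_n$, for $z\in W_n$ and $s\ge0$.

**(P2)** The premises are a value $(u,v)$ of $\mathsf T_{\sigma,n}$ and a value $y_c$ of $\mathsf K_{\sigma,c}$ for each child $c$ of $n$. If $\sum_c y_c=u+z$ with $z\in W_n$, then $\mathsf K_{\sigma,n}$ derives $v+z$.

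**(P3)** Suppose $(\tau,a,b)$ fits $(\sigma,n)$, and let $a=m_0,\dots,m_k=b$ be the spine of $\tau[a,b]$. The premises are values $(u_i,v_i)$ of $\mathsf T_{\tau,m_i}$, and values $y_c$ of $\mathsf K_{\tau,c}$ for the off-spine children $c$ of $m_1,\dots,m_k$. Suppose that $z_i\in W_{m_i}$ and $s,t>0$ satisfy
$$u_i+z_i=v_{i-1}+z_{i-1}+\sum_{c\text{ off-spine child of }m_i}y_c\qquad(1\le i\le k),$$
$$r:=s\delta+(u_0+z_0,\ v_k+z_k)\ \ge\ 0.$$
Then $\mathsf T_{\sigma,n}$ derives $r+tp$.

The scalars $s,t$ and the vectors $z,z_i$ are existentially quantified, so all these relations are definable.

**Monotonicity.** Order the variables by the states of their nodes. Within one state, put the $\mathsf K$-variables before the $\mathsf T$-variables, and break the remaining ties arbitrarily. Consider a path from $X$ to $X$ through variables $\ge X$, and let $q_0$ be the state of $X$.

Suppose first that $X$ is a $\mathsf K$-variable. The path traces a closed walk in the state graph, in which a (P3) step follows the spine from its designated premise up to $b$. That spine belongs to a loop at the state of the conclusion. So $q_0$ is the least state of the walk, and by (H) every $z\in W_X$ is supported on live counters throughout the walk.

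Along the path, add $z$ to each $\mathsf K$-value and $(0,z)$ to each $\mathsf T$-value. If a (P2) step is entered through a child, add $z$ to its auxiliary vector. In a (P3) step, add $z$ to $z_i$ for every spine node $m_i$ strictly above the node of the designated premise. All instances remain valid.

Suppose next that $X$ is a $\mathsf T$-variable. A $\mathsf T$-premise leads either to a $\mathsf K$-variable of the same state or to a $\mathsf T$-variable of no greater state. Hence the path contains only $\mathsf T$-variables of state $q_0$. Given $(z,z')\in W_X$, add it to every value on the path. In each (P3) step, add $z$ to the $z_i$ below the designated premise and $z'$ to those above it. This is allowed by (H).

So Proposition 4 applies to the grammar.

**Soundness.** We claim that $\mathrm{val}(\mathsf T_{\sigma,n})\subseteq\widehat T_n$, and that every value of $\mathsf K_{\sigma,n}$ is the component $v_n$ of a rational pump of the subrun at $n$. We induct on derivations. Only (P3) needs an argument.

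Its premises and the $z_i$ assemble into a rational pump of the loop $\tau[a,b]$, with endpoint increments $h=(u_0+z_0,v_k+z_k)$. Let $z=|x_a-x_n|+|x_b-x_n|$, with absolute values taken componentwise, and put $\delta'=\delta+(z,z)\ge0$.

Shift the loop $\tau[a,b]$ and its extensions by $z$. This shows that $\delta'\in T_n$, and that $\delta'+jh\in T_n$ for arbitrarily large integers $j$. For such a $j\ge1/s$,
$$r+(sz,sz)=s\delta'+h=\tfrac1j(\delta'+jh)+\big(s-\tfrac1j\big)\delta'\in\widehat T_n.$$
Since $\operatorname{supp}\delta\subseteq\operatorname{supp}p$, Lemma 1 gives $r+tp\in\widehat T_n$.

**Approximate completeness.** Let $\sigma'\in\mathcal D$ extend $\sigma\in\mathcal H$ with pump $w$. We claim that
$$w_n+\varepsilon g^\sigma_n\in\mathrm{val}(\mathsf T_{\sigma,n})\qquad\text{for all nodes $n$ and rational }\varepsilon>0.\tag{4}$$
We induct on the size of the loop inserted at $n$, simultaneously for all $\sigma,\sigma',n$. A trivial loop is covered by (P1).

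Otherwise $(\sigma',n^-,n^+)$ extends some $(\tau,a,b)\in\mathcal B$, with a pump $w'$. This basis element fits $(\sigma,n)$. The loop at $n$ is the disjoint union of the loops inserted at the nodes of $\tau[a,b]$. Since $a\ne b$, each of those is strictly smaller.

By induction, $w'_m+\eta g^\tau_m$ is derivable for every node $m$ of $\tau[a,b]$ and every rational $\eta>0$. These values satisfy (1). Apply (P2) in the side subtrees and then (P3), with all auxiliary vectors zero, $s=1$ and $t=\eta$. By (2), $r=w_n+\eta\,\partial g^\tau\ge0$. By (3), the conclusion is $w_n+\eta Ng^\sigma_n$. Taking $\eta=\varepsilon/N$ proves (4).

**Conclusion.** The convex cone $K=\mathrm{val}(\mathsf K_{\rho,\rm root})\cap V$ is definable. By soundness, $K\subseteq\mathbb Q_{\ge0}P_\rho$. By (4) and (P2), $P_\rho$ lies in the closure of $K$. The two cones therefore have the same closure. ∎

## 6. Tame sets

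A *frame* for $X\subseteq\mathbb Z^e$ is an affine map $\varphi:\mathbb Z^m\to\mathbb Z^e$, with $m\ge0$, such that for all $n\in\mathbb N^m$ and $v\in\mathbb N_{>0}^m$,
$$\varphi(n+tv)\in X\quad\text{for all sufficiently large }t\in\mathbb N.$$
Its *rank* is the rank of its linear part. For $D\in\mathbb N$, write
$$\varphi[D]=\{\varphi(n):n_j\ge D\text{ for all }j\}.$$

Call $X$ *tame* if, for every affine subspace $A$, the set $X\cap A$ is covered by finitely many sets $\varphi[0]$, where each $\varphi$ is a frame for $X$ with image in $A$. Tameness is preserved by finite unions, by intersection with affine subspaces, and by adding or deleting constant coordinates.

**Proposition 6.** *$\mathrm{Reach}(\mathcal S,\emptyset)$ is tame.*

*Proof.* Fix $q$ and $A$. By Lemma 3, the root vectors of the runs in $\mathcal D$ form a finite union of sets $x+P$, where $P=P_\rho$ and $x$ is the root vector of $\rho$. By Proposition 5 and Gordan's lemma, the monoid
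$$(P-P)\cap\overline{\mathbb Q_{\ge0}P}$$
is finitely generated. Let the columns of $G$ generate it, and put $\varphi(n)=x+Gn$. Then $x+P\subseteq\varphi[0]$, and $\varphi$ has image in $A$.

It remains to show that $\varphi$ is a frame. Choose $f_1,\dots,f_r\in P$ generating the group $P-P$. For $v\in\mathbb N_{>0}^m$, the vector $Gv$ is in the relative interior of the closed cone, and hence in that of $\mathbb Q_{\ge0}P$. So $kGv\in f_1+\dots+f_r+P$ for some $k\ge1$.

For each $0\le t_0<k$, the vector $G(n+t_0v)$ is an integer combination of the $f_i$. Adding sufficiently many copies of $kGv$ therefore puts it in $P$. ∎

Let $\dim Z$ be the least $r$ such that finitely many affine subspaces of dimension at most $r$ cover $Z$, with $\dim\emptyset=-1$.

**Lemma 7.**

(a) *If $\varphi$ is a frame for $X$ and $S\supseteq X$ is semilinear, then $\varphi[D]\subseteq S$ for some $D$.*

(b) *For every frame $\varphi$ and every $D$, we have $\dim(\varphi[0]\setminus\varphi[D])<\operatorname{rank}\varphi$.*

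(c) *If $X$ is tame and an ultrafilter $\mathfrak u$ on $\mathbb Z^e$ contains every semilinear superset of $X$, then some frame $\varphi$ for $X$ has $\varphi[D]\in\mathfrak u$ for all $D$.*

(d) *If $X_1,\dots,X_k$ are tame and $S\supseteq\prod X_i$ is semilinear, then $\prod S_i\subseteq S$ for some semilinear sets $S_i\supseteq X_i$.*

*Proof.* (a) Otherwise some linear component of $\{n\in\mathbb N^m:\varphi(n)\notin S\}$ is unbounded in every coordinate. The sum of its periods is then strictly positive, which contradicts the definition of a frame.

(b) Let $g_1,\dots,g_m$ be the columns of the linear part. Choose $k\ge1$ such that every $kg_j$ is an integer combination of every subfamily that spans the column space. Fix such combinations, and take $D'$ sufficiently large.

Let $n\in\mathbb N^m$. If the columns with $n_j\ge D'$ span the column space, add $kD$ to each remaining coordinate and compensate on the large ones. This shows that $\varphi(n)\in\varphi[D]$. If they do not span it, then $\varphi(n)$ lies in one of finitely many translates of a proper subspace spanned by columns.

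(c) Take an affine subspace $A$ of least dimension with $A\cap\mathbb Z^e\in\mathfrak u$. Cover $X\cap A$ by frames $\varphi_i$ with image in $A$. The semilinear set $(\mathbb Z^e\setminus A)\cup\bigcup_i\varphi_i[0]$ contains $X$, so some $\varphi_i[0]$ belongs to $\mathfrak u$. By (b) and the choice of $A$, so does every $\varphi_i[D]$.

(d) Otherwise the sets $(\prod S_i)\setminus S$ have the finite intersection property, so they lie in a common ultrafilter. Apply (c) to its projections, and let $\varphi$ be the product of the resulting frames. This is a frame for $\prod X_i$, and every $\varphi[D]$ lies in the ultrafilter. By (a), so does $S$, a contradiction. ∎

**Lemma 8.** *Let $\mathrm{cl}$ be a closure operator on the subsets of a semilinear set. Suppose that for every semilinear $S$:*

(i) *$\mathrm{cl}(S)$ is tame;*

(ii) *for every semilinear $U\supseteq\mathrm{cl}(S)$, there is a semilinear $S'\supseteq\mathrm{cl}(S)$ with $\mathrm{cl}(S')\subseteq U$.*

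*Then, whenever $S,U$ are semilinear and $\mathrm{cl}(S)\subseteq U$, there is a closed semilinear set between $S$ and $U$.*

*Proof.* We induct on $r=\dim(U\setminus S)$. If $r=-1$, then $S$ is closed.

Otherwise, by (i), the set $\mathrm{cl}(S)\setminus S$ is covered by finitely many sets $\varphi_i[0]$, where the $\varphi_i$ are frames for $\mathrm{cl}(S)$ of rank at most $r$. Apply (ii) to
$$U'=U\cap\Big(S\cup\bigcup_i\varphi_i[0]\Big).$$
The resulting set $S'$ contains $S$. By Lemma 7(a), it also contains $\varphi_i[D]$ for some $D$ and all $i$. By Lemma 7(b), $\dim(U'\setminus S')<r$. Apply the induction hypothesis to $S'$ and $U'$. ∎

## 7. Continuity and the proof of Theorem A

Call a set $L$ of configurations of $\mathcal S$ *realizable* if it is the restriction of some $\mathrm{Reach}(\mathcal S',\emptyset)$ to the states of $\mathcal S$. Here $\mathcal S'$ is any hierarchical system with the same counters that contains those states with the same live sets. Its rules may be unrelated to those of $\mathcal S$.

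We record four facts.

- Realizable sets are tame, by Proposition 6.
- Semilinear sets of configurations are realizable. Use a fresh state for each linear component, with a nullary rule for its base and unary rules for its periods.
- If $L$ and $L'$ are realizable, so are $L\cup L'$ and $\mathrm{Reach}(\mathcal S,L)$. Use disjoint copies of the realizing systems, connected by one-way unary rules. The connecting rules lie on no closed walk.
- Realizability is preserved by adding counters that are live everywhere and have value zero.

**Proposition 9 (continuity).** *If $L$ is realizable and $U\supseteq\mathrm{Reach}(\mathcal S,L)$ is semilinear, then $\mathrm{Reach}(\mathcal S,L')\subseteq U$ for some semilinear set of configurations $L'\supseteq L$.*

*Proof.* We induct on the number of states that are heads of rules, for all numbers of counters at once. We may assume that $U$ consists of configurations. If there are no heads, take $L'=U$.

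Otherwise let $q$ be the least head. Put $R=\mathrm{Reach}(\mathcal S,L)$ and $R_q=\{x:(q,x)\in R\}$. A *$q$-node* is a node with state $q$.

**Step 1: derivations between consecutive $q$-nodes.** Let $\mathcal S_0$ be $\mathcal S$ without the rules with head $q$. Let $F(Y)$ consist of $\mathrm{Reach}(\mathcal S_0,Y)$ and everything produced from that set by one rule with head $q$. Note that $F(R)=R$. We claim:

> **(C1)** If $Y$ is realizable and $U'\supseteq F(Y)$ is semilinear, then $F(Y')\subseteq U'$ for some semilinear $Y'\supseteq Y$.

The set $Z=\mathrm{Reach}(\mathcal S_0,Y)$ is tame. For a $k$-ary rule with head $q$, the tuples from which it produces nothing outside $U'$ form a semilinear superset of $Z^k$. By Lemma 7(d), there is a semilinear $Z'$ with $Z\subseteq Z'\subseteq U'$ that all these rules map into $U'$. The induction hypothesis for $\mathcal S_0$, with bound $Z'$, now gives (C1).

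Let $\mathcal S^+$ be $\mathcal S$ with $1+d$ new counters that are live everywhere and on which all rule vectors vanish. Write its configurations as $(j,s,c)$, where $j\in\mathbb N$, $s\in\mathbb N^d$ and $c$ is a configuration of $\mathcal S$. It has the same heads as $\mathcal S$, so (C1) also holds for its operator $F^+$.

**Step 2: paths between $q$-nodes.** For $x,y\in N_q$, write $x\leadsto y$ if some derivation has root $(q,y)$, one distinguished assumption $(q,x)$, and all other assumptions in $R$. This relation is reflexive and transitive, and $R_q$ is closed under it.

All states on the distinguished path are heads, so they are $\ge q$. By (H),
$$x\leadsto y\ \text{ and }\ z\in N_q\quad\Longrightarrow\quad x+z\leadsto y+z.\tag{5}$$

We claim:

> **(C2)** For every semilinear relation $\Theta\supseteq{\leadsto}$, there is a semilinear $S\supseteq R$ with the following property. Suppose a derivation has root $(q,y)$ and an assumption $(q,x)$, and all its other assumptions and all its non-root $q$-nodes lie in $S$. Then $(x,y)\in\Theta$.

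For $B\subseteq N_q^2$, put
$$\mathrm{cl}(B)=\{(s,y):(s,x)\in B\text{ and }x\leadsto y\text{ for some }x\}.$$
If $B$ is semilinear, then the set
$$Y_B=\{(0,0,c):c\in R\}\cup\{(1,s,(q,x)):(s,x)\in B\}$$
is realizable. The first new counter counts assumptions of the second kind. Hence
$$(s,y)\in\mathrm{cl}(B)\iff(1,s,(q,y))\in\mathrm{Reach}(\mathcal S^+,Y_B).$$
So $\mathrm{cl}(B)$ is tame. In particular ${\leadsto}=\mathrm{cl}(\mathrm{Id})$ is tame, where $\mathrm{Id}$ is the diagonal of $N_q^2$.

Condition (ii) of Lemma 8 follows by applying Lemma 7(d) to $\mathrm{cl}(B)\times{\leadsto}$. Lemma 8 therefore gives a closed semilinear relation $I$ with $\mathrm{Id}\subseteq I\subseteq\Theta$. The relation
$$\Theta'=\{(x,y)\in N_q^2:\ \forall s\ \big((s,x)\in I\Rightarrow(s,y)\in I\big)\}$$
is semilinear and transitive, and ${\leadsto}\subseteq\Theta'\subseteq\Theta$.

By (C1) for $F^+$, there is a semilinear $Y'\supseteq Y_{\mathrm{Id}}$ such that $(1,x,(q,y))\in F^+(Y')$ implies $(x,y)\in\Theta'$. Let $S=\{c:(0,0,c)\in Y'\}$.

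Cut a derivation as in (C2) at all its $q$-nodes. By the choice of $S$, consecutive $q$-nodes on the distinguished path are related by $\Theta'$. Transitivity proves (C2).

**Step 3: a hypothetical failure.** There are only countably many semilinear sets. Using (C1), choose semilinear sets
$$U=S_1\supseteq S_2\supseteq\dots\supseteq R$$
such that $F(S_{k+1})\subseteq S_k$ for all $k$, and every semilinear superset of $R$ contains some $S_k$.

Suppose the proposition fails. Then for each $i$ there is a derivation with assumptions in $S_i$ and root outside $S_1$.

For $2\le k\le i$, a node of this derivation lies in $F(S_k)\subseteq S_{k-1}$ whenever all $q$-nodes strictly below it lie in $S_k$. We can therefore start at the root and choose, successively for $k=2,\dots,i$, a lowest $q$-node outside $S_k$ strictly below the previously chosen node. Let $x_{k,i}$ be its vector. All $q$-nodes strictly below it lie in $S_k$, so
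$$(q,x_{k,i})\in S_{k-1}\setminus S_k.\tag{6}$$
By (C2), for every semilinear $\Theta\supseteq{\leadsto}$ and every sufficiently large $k$,
$$(x_{k',i},x_{k,i})\in\Theta\qquad\text{whenever }k<k'\le i.\tag{7}$$

**Step 4: the contradiction.** By (6), the vectors $x_{k,i}$ approximate $R_q$ better as $k$ grows. We will use (7) to find a true $\leadsto$-step that makes the approximation worse, and then iterate it using (5).

Fix a nonprincipal ultrafilter on $\mathbb N$, and use "almost all" in its sense. Define an ultrafilter $\mathfrak u$ on $\mathbb Z^d$ by
$$Z\in\mathfrak u\iff\text{for almost all }k,\text{ for almost all }i,\quad x_{k,i}\in Z.$$
By (6), it contains every semilinear superset of the tame set $R_q$. Let $\varphi:\mathbb Z^m\to\mathbb Z^d$ be a frame for $R_q$ given by Lemma 7(c). Choose $k_1<k_2<\cdots$ such that, for each $j$ and almost all $i$,
$$x_{k_j,i}=\varphi(n_{j,i}),\qquad\text{with all entries of }n_{j,i}\text{ at least }j.$$

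Put $\psi(n)=(n,\varphi(n))$. Let $\ell_j\in(\mathbb N\cup\{\infty\})^{m+d}$ be the ultrafilter limit of $\psi(n_{j,i})$ over $i$. After passing to a subsequence in $j$, each coordinate of $\ell_j$ is of one of three kinds:

- *infinite*: always $\infty$;
- *fixed*: finite and constant;
- *rising*: finite and strictly increasing.

None of the first $m$ coordinates is fixed.

Let $\Psi$ be the set of pairs $(\varphi(n'),\varphi(n))$, with $n,n'\in\mathbb N^m$, such that $\psi(n)$ and $\psi(n')$ take the prescribed constant values on the fixed coordinates, and $\psi(n')$ strictly exceeds $\psi(n)$ on each rising coordinate.

The relation $\Psi$ is semilinear. For each $j$, it contains $(x_{k_{j+1},i},x_{k_j,i})$ for almost all $i$. By (7), its complement cannot contain $\leadsto$. So there are $n,n'$ as in the definition of $\Psi$ with
$$\varphi(n')\leadsto\varphi(n).$$

Put $f=\varphi(n')-\varphi(n)$, and fix $j$ with $\ell_j\ge\psi(n)$. Consider the semilinear set
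$$Z=\{x+tf:\ t\in\mathbb N,\ x\in N_q,\ (q,x)\notin S_{k_j},\ x\ge\varphi(n),\ x+tf\ge\varphi(n)\}.$$
For $x$ and $t$ as in this definition, all the vectors $x,x+f,\dots,x+tf$ are $\ge\varphi(n)$. By (5),
$$x+tf\leadsto\dots\leadsto x+f\leadsto x.$$
Since $x\notin R_q$ and $R_q$ is closed under $\leadsto$, the set $Z$ is disjoint from $R_q$. By Lemma 7(a), it is disjoint from $\varphi[D]$ for some $D$.

However, for almost all $i$, the point
$$x_{k_j,i}+Df=\varphi\big(n_{j,i}+D(n'-n)\big)$$
lies in both sets.

- It lies in $\varphi[D]$. On rising coordinates $n'-n\ge1$, and the other entries of $n_{j,i}$ exceed any given bound for almost all $i$.
- It lies in $Z$, with $x=x_{k_j,i}$ and $t=D$. We have $(q,x)\notin S_{k_j}$ by (6). On fixed and rising coordinates, $x\ge\varphi(n)$ and $f\ge0$. On infinite coordinates, both required inequalities hold for almost all $i$.

This contradiction proves the proposition. ∎

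**Proof of Theorem A.** Apply Lemma 8 to $\mathrm{cl}(S)=\mathrm{Reach}(\mathcal S,S)$. For semilinear $S$, this set is realizable and hence tame. Proposition 9, with $L=\mathrm{cl}(S)$, gives condition (ii). So the required set $I$ exists.

To decide whether a configuration $c$ is reachable, search in parallel for a run with root $c$ and for a semilinear set that omits $c$ and is closed under the rules. Closure under the rules is a Presburger sentence, so it can be checked. By the first part, with $L=\emptyset$ and $U$ the complement of $\{c\}$, exactly one search succeeds. ∎

## 8. Adjoint logic: proof of Theorem B

### 8.1 The calculus

A *mode theory* is a preorder in which the modes admitting weakening, and those admitting contraction, each form an upward-closed set.

Formulas of mode $m$ are built from atoms of mode $m$ using $\multimap,\otimes,\mathbf 1$, the finitary additives $\&,\oplus$, and two shifts. The shift ${\uparrow}^m_kA$ applies to $A$ of mode $k\le m$. The shift ${\downarrow}^n_mA$ applies to $A$ of mode $n\ge m$. A sequent $\Gamma\vdash C$, with $\Gamma$ a multiset, is *well formed* if all modes in $\Gamma$ are at least the mode of $C$.

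The rules are:

- the identity axiom and the usual left and right rules of intuitionistic linear logic for these connectives;
- weakening and contraction, for antecedents whose modes admit them;
- for either shift $\Diamond$,
$$\frac{\Gamma\vdash A}{\Gamma\vdash\Diamond A}\qquad\qquad\frac{\Gamma,A\vdash C}{\Gamma,\Diamond A\vdash C}.$$

Every sequent in a rule instance must be well formed.

This is the cut-free calculus of [1, §2] with its admissible structural rules made explicit. By cut elimination and the translations of [1, §4], a sequent is provable exactly when its succedent is inhabited in its context.

### 8.2 The decidable cases

Fix a goal sequent and let $\mathcal F$ be its set of subformulas. Their modes lie in a single component. A proof of the goal uses only formulas of $\mathcal F$, so its contexts are vectors in $\mathbb N^{\mathcal F}$.

If the component has no mode with contraction, every premise is smaller than its conclusion, and proof search terminates.

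**Lemma 10.** *If $C\in\mathcal F$ has a non-linear mode, then $\{\Gamma\in\mathbb N^{\mathcal F}:\Gamma\vdash C\text{ is provable}\}$ is semilinear.*

*Proof.* If the mode of $C$ admits weakening, so does every permitted antecedent. The set is then upward closed among well-formed contexts. If the mode admits contraction, the set is downward closed among the contexts with any one given support. In both cases, Dickson's lemma gives semilinearity. ∎

Suppose the component has no linear mode. By Lemma 10, the provable sequents over $\mathcal F$ form a semilinear set. Every rule, including the additive ones, is a Presburger relation. We can therefore search in parallel for a proof and for a semilinear set of sequents that is closed under the rules and omits the goal. This proves the decidable side of part 2.

For part 1, suppose there are no additives and the component has no linear diamond.

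**A system for provability.** The rule instances over $\mathcal F$ fall into finitely many schemes
$$\frac{\Gamma_1,\Delta_1\vdash C_1\quad\cdots\quad\Gamma_k,\Delta_k\vdash C_k}{\Gamma_1,\dots,\Gamma_k,\Delta\vdash C}\qquad(0\le k\le2).$$
Only the $\Gamma_i$ vary, subject to well-formedness. Keep the schemes that have a well-formed instance. In each of them, the mode of every $C_i$ is comparable with the mode of $C$.

Order $\mathcal F$ linearly so that proper subformulas are smaller. Define a system $\mathcal S$ with one counter for each formula of $\mathcal F$. Its *main states* are the pairs $(C,B)\in\mathcal F^2$ with $\mathrm{mode}(B)\ge\mathrm{mode}(C)$, and
$$\Lambda(C,B)=\{A\in\mathcal F:\mathrm{mode}(A)\ge\mathrm{mode}(C)\}.$$
The configuration $((C,B),\Gamma)$ represents the sequent $\Gamma\vdash C$.

For every scheme, and all main states $(C,B)$ and $(C_i,B_i)$ with $B_i\le B$, add fresh states $p_i$ with $\Lambda(p_i)=\Lambda(C_i,B_i)$, together with the rules
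$$\big(p_i;\ (C_i,B_i);\ -\Delta_i\big)\qquad\text{and}\qquad\big((C,B);\ p_1,\dots,p_k;\ \Delta\big).$$

Reachable main configurations represent provable sequents. Conversely, a proof becomes a run when each sequent is annotated with its largest formula $B$. So it suffices to show that an unprovable goal is omitted by some semilinear set closed under the rules of $\mathcal S$. Parallel search then decides provability.

**Reduction to a hierarchical system.** Call a main state $(C,B)$ *non-linear* if the mode of $C$ is non-linear. Form $\mathcal S'$ by redirecting every rule with a non-linear main head to a fresh copy of that head. In $\mathcal S'$, non-linear main states have no incoming edges, and their copies have no outgoing edges.

We claim that $\mathcal S'$ is hierarchical. Along a closed walk, all main states are linear and $B$ is constant. So the modes of their succedents have a common upper bound $t=\mathrm{mode}(B)$. Let $a$ be maximal among these modes.

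Suppose that not all of them are $\le a$. Then two consecutive ones satisfy $r\le a$ and $b\not\le a$. They are comparable, so $r\le b$. Maximality gives $a\not\le b$. Thus $r\le a,b\le t$ is a linear diamond, a contradiction.

Hence $a$ is greatest, and a main state of mode $a$ has the least live set among the main states of the walk. Each auxiliary state has the live set of its predecessor. This proves the claim.

**The invariant.** Let $L$ consist of the configurations at non-linear main states that represent provable sequents. Let $U$ consist of all configurations of $\mathcal S'$ except:

- those representing the unprovable goal;
- those representing unprovable sequents at non-linear main states or their copies.

Both sets are semilinear by Lemma 10, and $\mathrm{Reach}(\mathcal S',L)\subseteq U$. Theorem A gives a semilinear set $I$, closed under $\mathcal S'$, with $L\subseteq I\subseteq U$.

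Delete the copied states from $I$. The result is closed under $\mathcal S$. Indeed, a redirected rule applied within $I$ produces a configuration in $U$, which therefore represents a provable sequent. The corresponding configuration at the original head is in $L\subseteq I$. This proves the decidable side of part 1.

### 8.3 The undecidable cases

Consider a two-counter machine with increments, decrements and zero tests, which accepts in state $s_f$ with both counters zero. Acceptance from $(s_0,0,0)$ is undecidable.

For part 1, take the linear diamond $r\le a,b\le t$. For part 2, let $r=a=b=t$ be the linear mode.

Use an atom $s$ of mode $r$ for each machine state, an atom $\alpha_1$ of mode $a$, and an atom $\alpha_2$ of mode $b$. Let $c_i$ be $\alpha_i$ shifted down to $r$. The *instructions* are the following formulas.

| Machine step | Instruction |
|---|---|
| accept | $s_f$ |
| $s\to s'$, incrementing counter $i$ | $(c_i\multimap s')\multimap s$ |
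| $s\to s'$, decrementing counter $i$ | $(c_i\otimes s')\multimap s$ |
| $s\to s'$, if counter $i$ is zero | $Z_i(s')\multimap s$ |

In part 1, put $Z_1(s')={\downarrow}^b_r{\uparrow}^b_rs'$ and $Z_2(s')={\downarrow}^a_r{\uparrow}^a_rs'$.

In part 2, put $Z_i(s')=s'\mathbin{\&}z_i$ for new atoms $z_i$, and add the instructions $z_i$ and $(c_{3-i}\otimes z_i)\multimap z_i$. Then replace every instruction $A$ by $A\mathbin{\&}\mathbf 1$, so that instructions can be discarded.

Choose a sequence of successively comparable modes that starts with $r,t$ and ends at a mode with contraction. Let $A^*$ be $A$ shifted along this sequence. We claim that **the machine accepts if and only if $\Pi^*\vdash s_0^*$ is provable for some subset $\Pi$ of the instructions.** There are finitely many subsets, so the claim implies undecidability.

*From a computation to a proof.* By induction on an accepting computation from $(s,i,j)$, there is a multiset $\Gamma$ of instructions such that
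$${\uparrow}^t_r\Gamma,\ \alpha_1^{\,i},\ \alpha_2^{\,j}\vdash s$$
is provable. Each machine step uses the left rules on its instruction, followed by the right rules on the antecedent of that instruction.

For a zero test of counter 1 in part 1, all remaining hypotheses have mode $t$ or $b$, so the shifts through $b$ are allowed. Counter 2 is symmetric. In part 2, the branch proving $z_i$ consumes the other counter, and each branch discards the instructions needed by the other.

Thus ${\uparrow}^t_r\Gamma\vdash{\uparrow}^t_rs_0$ is provable for some $\Gamma$. A provable sequent with all formulas at one mode remains provable when all of them are shifted to a comparable mode. Hence $\Gamma^*\vdash s_0^*$ is provable, and contraction removes repetitions.

*From a proof to a computation.* For a mode $m$, put
$$H_m=\{(i,j)\in\mathbb N^2:\ i=0\text{ unless }m\le a,\quad j=0\text{ unless }m\le b\}.$$
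These monoids decrease as $m$ increases, and $H_m=\{0\}$ for non-linear $m$.

Interpret each formula $A$ of mode $m$ as a set $[\![A]\!]\subseteq H_m$:
$$[\![\mathbf 1]\!]=\{0\},\qquad[\![A\otimes B]\!]=[\![A]\!]+[\![B]\!],\qquad[\![A\multimap B]\!]=\{x\in H_m:x+[\![A]\!]\subseteq[\![B]\!]\}.$$
Interpret $\&$ and $\oplus$ as intersection and union within $H_m$. Interpret a shift to mode $m$ as intersection with $H_m$.

Every provable sequent $\Gamma\vdash C$ satisfies $\sum_{A\in\Gamma}[\![A]\!]\subseteq[\![C]\!]$, by induction on proofs. The right rules use that this sum lies in $H_{\mathrm{mode}(C)}$, by well-formedness. Weakening and contraction are sound because they apply only to subsets of $\{0\}$.

Let $[\![\alpha_1]\!]=\{(1,0)\}$, $[\![\alpha_2]\!]=\{(0,1)\}$ and $[\![z_i]\!]=\{x\in\mathbb N^2:x_i=0\}$. Let $[\![s]\!]$ be the set of counter values from which the machine accepts when started in $s$. In both parts,
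$$[\![Z_i(s')]\!]=\{x\in[\![s']\!]:x_i=0\}.$$
So the interpretation of every instruction contains $0$. Shifts preserve and reflect membership of $0$. A proof of $\Pi^*\vdash s_0^*$ therefore gives $0\in[\![s_0]\!]$, and the machine accepts. This completes the proof of Theorem B. ∎

In particular, inhabitation without additives is decidable whenever the linear modes form a chain, however many affine, strict and unrestricted modes there are.

## 9. Data trees and ML: proof of Theorem C

A *matching rule* consists of states $p,p',q$ and finitely many triples $(l_j,r_j,o_j)$ of vectors in $\mathbb N^d$. For any $x,y\in\mathbb N^d$ and $n_j\in\mathbb N$, it allows the step
$$\frac{\big(p,\ x+\sum_jn_jl_j\big)\qquad\big(p',\ y+\sum_jn_jr_j\big)}{\big(q,\ x+y+\sum_jn_jo_j\big)}.$$

The extended BVASS of [15] are BVASS with such rules, in which the $l_j,r_j,o_j$ are unit vectors. That is, the same arbitrary amount is removed from one counter of each child and added to one counter of the parent. The labels of the input tree can be guessed and kept in the state.

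We simulate a matching rule using new counters, with unit vectors $\lambda_j$ and $\mu_j$, that are not live at any original state. Add three fresh states $\bar p,\bar p',\bar q$, at which all counters are live, and the rules
$$(\bar p;\,p;\,0),\qquad(\bar p;\,\bar p;\,\lambda_j-l_j),\qquad(\bar p';\,p';\,0),\qquad(\bar p';\,\bar p';\,\mu_j-r_j),$$
$$(\bar q;\,\bar p,\bar p';\,0),\qquad(\bar q;\,\bar q;\,o_j-\lambda_j-\mu_j),\qquad(q;\,\bar q;\,0).$$

The new counters are zero at $p$, $p'$ and $q$. So the three self-loops with index $j$ are taken equally often, and the simulation is exact. The resulting system has only two live sets, one contained in the other. By Theorem A, its reachability problem is decidable.

Jacquemard, Segoufin and Dimino [15] reduce satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite unranked ordered data trees to reachability in extended BVASS. This logic has the child, next-sibling, descendant, following-sibling and data-equality predicates. Cotton-Barratt, Murawski and Ong [16] reduce observational equivalence for their finitary fragment of ML to the same problem. Both problems are therefore decidable. ∎

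## References

1. J. Jang, S. Roshal, F. Pfenning, B. Pientka. Adjoint natural deduction (extended version). arXiv, February 2024.
2. P. N. Benton. A mixed linear and non-linear logic: proofs, terms and models. CSL 1994.
3. K. Pruiksma, W. Chargin, F. Pfenning, J. Reed. Adjoint logic. Manuscript, 2018.
4. E. W. Mayr. An algorithm for the general Petri net reachability problem. *SIAM J. Comput.* 13, 1984.
5. K. Reinhardt. Reachability in Petri nets with inhibitor arcs. *ENTCS* 223, 2008.
6. R. Guttenberg, W. Czerwiński, S. Lasota. Reachability and related problems in vector addition systems with nested zero tests. LICS 2025.
7. C. Bizière, J. Leroux, G. Sutre. Solving the reachability problem for branching vector addition systems via semilinear inductive invariants. arXiv:2607.09558, 2026.
8. P. de Groote, B. Guillaume, S. Salvati. Vector addition tree automata. LICS 2004.
9. P. Lincoln, J. Mitchell, A. Scedrov, N. Shankar. Decision problems for propositional linear logic. *Ann. Pure Appl. Logic* 56, 1992.
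10. A. P. Kopylov. Decidability of linear affine logic. *Inform. and Comput.* 164, 2001.
11. M. Okada, K. Terui. The finite model property for various fragments of intuitionistic linear logic. *J. Symbolic Logic* 64, 1999.
12. R. Lazić, S. Schmitz. Nonelementary complexities for branching VASS, MELL, and extensions. *ACM Trans. Comput. Logic* 16, 2015.
13. K. Chaudhuri. Undecidability of multiplicative subexponential logic. Linearity 2014; arXiv:1502.04769.
14. M. Bojańczyk, C. David, A. Muscholl, T. Schwentick, L. Segoufin. Two-variable logic on data trees and XML reasoning. PODS 2006.
15. F. Jacquemard, L. Segoufin, J. Dimino. $\mathrm{FO}^2(<,+1,\sim)$ on data trees, data tree automata and branching vector addition systems. *Log. Methods Comput. Sci.* 12(2:3), 2016.
16. C. Cotton-Barratt, A. S. Murawski, C.-H. L. Ong. ML and extended branching VASS. ESOP 2017.
17. P. Jančar. Decidability of a temporal logic problem for Petri nets. *Theoret. Comput. Sci.* 74, 1990.
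18. J. Leroux. Vector addition systems reachability problem (a simpler solution). Turing-100, 2012.
19. C. Bizière, J. Leroux, G. Sutre. Bridging the gap between plain VASS and branching VASS. FoSSaCS 2026; arXiv:2609.15869.
20. C. Bizière, J. Leroux, G. Sutre. A forward-only construction of semilinear inductive invariants for VAS. arXiv:2606.27166, 2026.
21. S. G. Simpson. Nonprovability of certain combinatorial properties of finite trees. In *Harvey Friedman's Research on the Foundations of Mathematics*, North-Holland, 1985.
22. S. Ginsburg, E. H. Spanier. Semigroups, Presburger formulas, and languages. *Pacific J. Math.* 16, 1966.
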